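\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\hspace*{\fill}$\diamond$\medskip}

\begin{document}
\title{On the structure of connected Jacobi diagrams\\ in all loop degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The perturbative invariants of knots and $3$--manifolds take their values in spaces of uni-trivalent graphs modulo the relations AS and IHX. We prove a structure theorem for these spaces that holds in all loop degrees. A connected diagram with $k\geq 3$ labelled legs is the sum of an element that is alternating in the legs and of a combination of smaller connected diagrams with a chord or a fork added at their legs. As a consequence, it is a combination of diagrams that can be built without ever using more than $k+1$ legs.

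We deduce that all diagrams with three legs are alternating, that the diagrams with four legs are generated by ladders over Vogel's algebra $\Lambda$, and that $\Lambda$ is generated by Vogel's elements $t$ and $x_n$. We also prove that all diagrams with three or five unlabelled legs vanish. Thus, in every loop degree, the terms of the Kontsevich integral with at most six legs are independent of the orientation of the knot.
\end{abstract}

\section{Introduction}

\subsection{Short introduction}

The logarithm of the Kontsevich integral of a knot is a series of connected uni-trivalent graphs. Such a graph has a loop degree $g$, which is its first Betti number, and a number $k$ of legs. For a fixed $g\geq 2$, the series is the expansion of a finite combination of trivalent graphs decorated by rational functions \cite{GR,GK}. The terms with $k$ legs come from the Taylor coefficients of order $k$ at $1$.

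In \cite{Les1}, Lescop constructed a two-loop invariant $\mathcal{Q}(x,y,z)$ of this kind as an equivariant triple intersection in a configuration space. She proved that $\mathcal{Q}(1,1,1)$ is six times the Casson--Walker invariant of the ambient rational homology sphere, and that $\mathcal{Q}$ is independent of the orientation of the knot. Her construction extends to all loop degrees, see \cite{Les2}. These two properties then lead to two questions about the target spaces. How many invariants are there in higher loop degrees? Can they detect the orientation of a knot?

Both questions have mostly been studied for small $g$, or in small total degree. The general published upper bounds that we know are of factorial type, see \cite{Za}. The second question asks whether diagrams with an odd number of legs vanish \cite{BN}. They do up to total degree $12$ \cite{Kn0}, for $g\leq 3$ by work of Moskovich and Ohtsuki \cite{MO}, and for $g=4$ by work of Kuperberg \cite{Ku}.

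Here, we let $g$ be arbitrary. This point of view goes back to Vogel \cite{Vo}, who introduced the algebra $\Lambda$ of alternating three-legged diagrams and a subalgebra $\Lambda_0$ generated by explicit elements. Kneissler \cite{Kn1,Kn2} and Patureau-Mirand \cite{PM} studied $\Lambda_0$ in detail. The equality $\Lambda=\Lambda_0$ is Conjecture 1.2 in \cite{Kn2}. Whether every three-legged diagram is alternating is recorded as unknown in \cite{PM} and, more recently, in \cite{KS}.

Our main result, Theorem~\ref{thmmain}, gives generators for the diagrams with any number $k\geq 3$ of legs. It settles these two problems, it gives a bound that is exponential in $g$ for each $k$, and it shows that there are no odd invariants with fewer than seven legs. We do not solve the orientation problem for seven legs or more.

The proof is elementary. Its key estimate, Proposition~\ref{propdist}, is a diagrammatic counterpart of a principle from Kostrikin's theory of sandwich elements in Lie algebras \cite{Ko}, according to which brackets of sandwiches are thicker sandwiches.

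\subsection{On the spaces $F(X)$}

All vector spaces are over $\QQ$. A {\em diagram\/} on a finite set $X$ is a finite graph whose vertices are univalent or trivalent. The univalent vertices are called {\em legs\/} and are labelled bijectively by $X$. Each trivalent vertex carries a cyclic order of its half-edges. Loops and multiple edges are allowed. From now on, the {\em degree\/} of a diagram is its number of trivalent vertices. The {\em strut\/} is the connected diagram with two legs and degree $0$.

Let $F(X)$ be the space generated by the connected diagrams on $X$ modulo the relations AS and IHX of \cite{BN}. It is finite-dimensional in each degree. We use the following notation.
\begin{itemize}
\item $F_k=F(\{1,\dots,k\})$.
\item $F(X)^{\alt}$ is the subspace of {\em alternating\/} elements, on which the permutations of $X$ act by their signs, and $\Alt$ is the usual projection onto it.
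\item $B_k$ is the quotient of $F_k$ obtained by forgetting the labels, and $B_{k,g}$ is its part of loop degree $g$. The diagrams of $B_{k,g}$ have degree $2g-2+k$.
\item $\Lambda=F_3^{\alt}$, and $t\in\Lambda$ is the triangle with three legs.
\item The {\em bubble\/} is the circle with two legs.
\end{itemize}

We shall use the following results of Vogel \cite{Vo}, which are also recalled in \cite[Section 1.3]{PM}.
\begin{itemize}
\item[(V1)] The insertion of an element of $\Lambda$ at a trivalent vertex of a connected diagram is independent of the vertex. It makes $\Lambda$ a commutative algebra, and it makes the positive degree part of $F(X)$ a $\Lambda$--module. Inserting a bubble in an edge of a connected diagram of positive degree multiplies it by $\pm 2t$.
\item[(V2)] $F_1=0$. The positive degree parts of $F_0$ and $F_2$ are free $\Lambda$--modules of rank one, generated by the theta graph and by the bubble, respectively.
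\end{itemize}

\subsection{Three operations}

Let $D$ be a diagram on $X$ and let $p\in X$.
\begin{itemize}
\item For $q\notin X$, let $\delta_p^qD$ be obtained by grafting a new leg $q$ on the edge that ends at $p$. The new vertex is oriented by the order (towards $q$, towards $p$, remaining half-edge). When $D$ is connected, $\delta_p^qD$ is called a {\em fork\/} at $\{p,q\}$.
\item For $q\in X\setminus\{p\}$, let $\mu_p^qD$ be obtained by grafting a new leg at $p$ in this way and by gluing it to the leg $q$. This is a diagram on $X\setminus\{q\}$.
\item For $q\in X\setminus\{p\}$, let $\Omega_{pq}D=\Omega_{qp}D$ be obtained by grafting new legs at $p$ and at $q$ and by gluing them to each other. We say that $\Omega_{pq}$ adds a {\em chord\/}.
\end{itemize}
These operations induce linear maps between the spaces $F(X)$. The first two raise the degree by one, and the third one raises it by two.

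\subsection{The structure theorem}

The following two theorems are proved in Section~\ref{secmain}.

\begin{theorem}
\label{thmmain}
If $X$ has at least three elements, then
$$F(X)=\sum_{p\neq q}\Omega_{pq}F(X)+\sum_{p\neq q}\delta_p^qF(X\setminus\{q\})+F(X)^{\alt}.$$
\end{theorem}

\begin{theorem}
\label{thmwidth}
Let $k\geq 3$. Then $F_k$ is spanned by the diagrams that are obtained from the strut by a sequence of operations $\delta$, $\mu$ and $\Omega$ with at most $k+1$ legs at each stage. In particular, for every $g$,
$$\dim B_{k,g}\leq (k+1)^{2(2g-2+k)}.$$
\end{theorem}

\subsection{Diagrams with at most five legs}

For $n\geq 1$, the {\em ladder\/} $L_n\in F_4$ is obtained by applying $\Omega_{12}^n$ to two struts that join $1$ to $3$ and $2$ to $4$. Up to sign, Vogel's element $x_n$ is the three-legged diagram $\mu_1^3L_n$. Recall that the {\em Klein group\/} is the subgroup of $\mathfrak{S}_4$ generated by the products of two disjoint transpositions.

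\begin{theorem}
\label{thmfew}
The following assertions hold in all degrees.
\begin{enumerate}
\item $F_3=\Lambda$.
\item The algebra $\Lambda$ is generated by $t$ and the $x_n$.
\item The $\Lambda$--module $F_4$ is generated by the ladders $L_n$ with permuted labels. The Klein group acts trivially on $F_4$, and $F_4^{\alt}=0$.
\item $B_3=0$ and $B_5=0$.
\end{enumerate}
\end{theorem}

\subsection{On the derived statements for knots and homology spheres}

Expand the Kontsevich integral in diagrams with unlabelled legs. Reversing the knot multiplies the terms with $k$ legs by $(-1)^k$, see \cite{BN}. A diagram with one, three or five legs has a component with one, three or five legs. Theorem~\ref{thmfew} and (V2) therefore give the following corollary.

\begin{corollary}
The terms with at most six legs of the Kontsevich integrals of a knot and of its reverse coincide in every loop degree.
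\end{corollary}

The space $B_{0,g}$ is dual to the space of primitive finite type invariants of integral homology spheres of Ohtsuki order $3(g-1)$, modulo those of lower order \cite{Le}. For $g=2$, it corresponds to the Casson invariant. Kneissler proved in \cite{Kn2} that the part of loop degree $d$ of the algebra generated by $t$ and the $x_n$ has dimension at most $\lfloor d^2/12+1/2\rfloor+1$. Together with (V2) and Theorem~\ref{thmfew}, this gives the following corollary.

\begin{corollary}
For $g\geq 2$,
$$\dim B_{0,g}=\dim B_{2,g-1}\leq\left\lfloor\frac{(g-2)^2}{12}+\frac12\right\rfloor+1.$$
Furthermore, $\dim B_{4,g}=O(g^3)$.
\end{corollary}

\subsection{Organization of the article}

We work with linear forms rather than with diagrams. A {\em form\/} on $F(X)$ is a linear map to $\QQ$ that vanishes outside one degree, which is called its degree. It is {\em symmetric in $p,q$\/} if it is invariant under the transposition $(pq)$. Composing a form with one of our three operations produces a form of lower degree.

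Section~\ref{secop} collects standard identities. In Section~\ref{secdist}, we associate with a form a distance between any two legs, and we estimate this distance after each operation. These estimates give the structure theorem by a descent argument in Section~\ref{secmain}. Theorem~\ref{thmfew} is proved in Sections~\ref{secfour} and \ref{secfive}.

\section{On the three operations}
\label{secop}

\subsection{Standard identities}

For any diagram $D$ on $X$ and any $q\notin X$, the relations AS and IHX imply the classical Leibniz rule
\begin{equation}
\label{eqleib}
\sum_{p\in X}\delta_p^qD=0.
\end{equation}
Indeed, the three ways of grafting $q$ next to a given trivalent vertex add up to zero by IHX. In the sum of these relations over all trivalent vertices, the two terms of each inner edge cancel by AS. So do the two terms of (\ref{eqleib}) that come from a strut.

\begin{lemma}
\label{lemid}
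The following identities hold on the positive degree part of $F(X)$.
\begin{itemize}
\item[(a)] For any $q\in X$, $\sum_{p\neq q}\mu_p^q=0$.
\item[(b)] For any $q\in X$, $\sum_{p\neq q}\Omega_{pq}=\pm 2t$.
\item[(c)] $\Omega_{pq}(1-(pq))=(1-(pq))\Omega_{pq}=\pm\delta_p^q\mu_p^q$.
\item[(d)] For $r\notin X$, $\delta_p^r+\delta_q^r$ commutes with $\Omega_{pq}$.
\item[(e)] $\mu_p^q\Omega_{pq}=\pm t\mu_p^q$.
\item[(f)] $\Alt\circ\mu_p^q$ vanishes on $F(X)^{\alt}$.
\end{itemize}
\end{lemma}
\bp For (a), graft a new leg as in (\ref{eqleib}) and glue it to $q$. The term where it is grafted at $q$ contains a loop edge and vanishes by AS. For (b), apply (a) to the leg $r$ of $\delta_q^rD$. The term $\mu_q^r\delta_q^rD$ is $D$ with a bubble inserted, and the other terms are the $\Omega_{pq}D$.

Identity (c) is IHX on the chord. Identity (d) is (\ref{eqleib}) for the four-legged tree formed by the chord. In (e), the left-hand side replaces the new vertex of $\mu_p^qD$ by a triangle. Finally, $\mu_{p'}^q=(pp')\mu_p^q(pp')$. Hence, for $R\in F(X)^{\alt}$, all the terms $\mu_p^qR$ in (a) have the same image under $\Alt$. This proves (f).
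\eop

\subsection{Removing the vertex next to a leg}

\begin{lemma}
\label{lemremove}
Let $D$ be a connected diagram of positive degree with at least two legs. Let $u$ be a leg and let $v$ be the adjacent trivalent vertex. Remove $u$, $v$ and the edge between them, so that the two other half-edges at $v$ end at new legs. If the result $D'$ is connected, then $D=\pm\mu_u^{u'}D'$, where the new legs are labelled $u$ and $u'$. Otherwise, $D$ is a combination of forks.
\end{lemma}
\bp The first case is the definition of $\mu$. In the second case, $D'$ has two components $D_1$ and $D_2$, each containing one new leg. Gluing the new legs to each other gives a connected diagram $E$, and $D$ is obtained by grafting $u$ on the glued edge. Equation (\ref{eqleib}) for $D_1$ gives $D=\pm\sum_p\delta_p^uE$, where $p$ runs over the other legs of $D_1$.
\eop

\section{On the distance between two legs}
\label{secdist}

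\subsection{Thick forms}

The {\em length\/} of an embedded path between two legs of a diagram is the number of trivalent vertices on this path. Let $\phi$ be a form on $F(X)$, and let $p\neq q$ be in $X$. Define the {\em distance\/} $d_\phi(p,q)$ as the least length of a path from $p$ to $q$ in a diagram $D$ such that $\phi(D)\neq 0$. It is infinite if $\phi=0$. It need not satisfy the triangle inequality, since $D$ varies.

Say that $\phi$ is {\em thick\/} if $\phi\,\delta_p^q=0$ and $\phi\,\Omega_{pq}=0$ for all $p\neq q$ in $X$.

\begin{lemma}
\label{lemthick}
If $|X|\geq 3$ and if $\phi$ is thick, then $d_\phi(p,q)\geq 3$ for all $p\neq q$, and $\phi$ vanishes on $tF(X)$.
\end{lemma}
\bp A connected diagram $D$ on $X$ has no path of length $0$. If it has a path of length $1$, then it is a fork up to sign. Assume that it has a path of length $2$ from $p$ to $q$. If the middle edge does not disconnect $D$, then $D\in\Omega_{pq}F(X)$. Otherwise, $D$ is a combination of forks by Lemma~\ref{lemremove} applied to $p$. In all cases $\phi(D)=0$. The last assertion follows from Lemma~\ref{lemid}(b).
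\eop

\begin{lemma}
\label{lemsym}
If $\phi$ is symmetric in $p,q$ and if $d_\phi(p,q)\geq 3$, then $d_\phi(p,q)\geq 4$.
\end{lemma}
\bp Let $D$ contain a path of length $3$ from $p$ to $q$. Write $D=D(h_1,h_2,h_3)$, where the $h_i$ are the half-edges that leave the path, in their order from $p$ to $q$. Orient the three vertices by the order (towards $p$, $h_i$, towards $q$).

By IHX, exchanging two consecutive $h_i$ changes $D$ by a diagram with a path of length $2$ from $p$ to $q$. Hence $\phi(D)$ is independent of the order of the $h_i$. Exchanging the labels $p$ and $q$ reverses this order and reverses three cyclic orders. Therefore
$$\phi(D)=\phi((pq)D)=-\phi(D(h_3,h_2,h_1))=-\phi(D).$$
\eop

\subsection{Variation of the distance}

\begin{proposition}
\label{propdist}
Let $\phi$ be a form on $F(X)$, and let $s$, $p$ and $q$ be distinct elements of $X$. Then
\begin{align}
d_{\phi\delta_p^q}(s,p)&\geq d_\phi(s,p)+d_\phi(s,q)-2,\label{eqfork}\\
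d_{\phi\Omega_{pq}}(s,p)&\geq d_\phi(s,p)+d_\phi(s,q)-3.\label{eqchord}
\end{align}
For $u\in X\setminus\{s\}$ and $u'\notin X$, the distances from $s$ to $u$ and to $u'$ with respect to $\phi\mu_u^{u'}$ are at least $d_\phi(s,u)-1$. In the three cases, the distance between two legs that are not involved in the operation does not decrease.
\end{proposition}

\noindent{\sc Proof of Proposition~\ref{propdist} assuming Lemma~\ref{lemtripod} below:}
Let $D$ contain a path of length $n$ from $s$ to $p$. In $\delta_p^qD$, this path extends to an embedded tree with ends $s$, $p$ and $q$ that contains $n$ trivalent vertices besides its branch point. In $\Omega_{pq}D$, it extends through the chord to such a tree with $n+1$ trivalent vertices besides its branch point. Lemma~\ref{lemtripod} then gives (\ref{eqfork}) and (\ref{eqchord}).

A path of length $n$ from $s$ to $u$ or to $u'$ in $D$ gives a path of length $n+1$ from $s$ to $u$ in $\mu_u^{u'}D$. A path between two legs that are not involved is unchanged by the operations.
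\eop

\begin{lemma}
\label{lemtripod}
Let $D$ contain an embedded tree with three ends, at the legs $s$, $p$ and $q$. Let $c$ be its branch point, and let $N$ be the number of the other trivalent vertices of $D$ on this tree. If $\phi(D)\neq 0$, then $N\geq d_\phi(s,p)+d_\phi(s,q)-2$.
\end{lemma}
\bp Assume that the branch from $c$ to $s$ contains one of the $N$ vertices, and let $v$ be the one adjacent to $c$. The IHX relation on the edge between $v$ and $c$ writes $D$ as a signed sum of two diagrams. In them, the half-edge that leaves the tree at $v$ is attached to the branch of $p$ and to the branch of $q$, respectively. Both diagrams contain a tree with the same $N$, and $\phi$ is nonzero on one of them.

By induction, we may thus assume that $N=i+j$, with $i$ vertices on the branch of $p$ and $j$ vertices on the branch of $q$. The tree then contains a path of length $i+1$ from $s$ to $p$ and a path of length $j+1$ from $s$ to $q$. So $i+1\geq d_\phi(s,p)$ and $j+1\geq d_\phi(s,q)$.
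\eop

\section{Proof of the structure theorem}
\label{secmain}

\subsection{Reduction to a descent lemma}

\begin{proposition}
\label{propkey}
Assume that $|X|\geq 3$. Let $\phi$ be a thick form on $F(X)$ such that $d_\phi(s,u)\geq 4$ for two legs $s\neq u$. Then $\phi=0$.
\end{proposition}

\noindent{\sc Proof of Theorem~\ref{thmmain} assuming Proposition~\ref{propkey}:}
Let $\phi$ be a thick form. For $p\neq q$, the form $\phi+\phi\circ(pq)$ is thick and symmetric in $p,q$. By Lemmas~\ref{lemthick} and \ref{lemsym}, its distance from $p$ to $q$ is at least $4$, so it vanishes. Thus every thick form is alternating.

In each degree, the thick forms are the dual of the quotient of $F(X)$ by the first two summands of the statement. Hence the permutations act by their signs on this quotient, and every $D\in F(X)$ has the same class as $\Alt(D)$.
\eop

Assume that Proposition~\ref{propkey} is false. Until the end of the next subsection, $\phi$ is a counterexample on some $F(X)$, whose degree is minimal among all counterexamples on all sets. For $u\in X$, set
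$$\phi_u=\phi\,\mu_u^{u'}.$$
This is a form on $F(X\cup\{u'\})$ of lower degree. Since $\phi$ vanishes on forks, Lemma~\ref{lemremove} shows that $\phi_u\neq 0$.

\begin{lemma}
\label{lemdesc}
Let $u\in X$. If $d_\phi(s,u)\geq 4$ for some $s\neq u$, then $\phi_u$ is thick.
\end{lemma}

\noindent{\sc Proof of Proposition~\ref{propkey} assuming Lemma~\ref{lemdesc}:}
Choose $s$ and $u$ with $d_\phi(s,u)\geq 4$, and let $r$ be a third element of $X$. The form $\phi_u$ is thick, so all its distances are at least $3$.

We claim that $d_\phi(r,u)\geq 4$. Let $\phi(D)\neq 0$, and let $D$ contain a path of length $n$ from $r$ to $u$. By Lemma~\ref{lemremove}, $D=\pm\mu_u^{u'}D'$ with $D'$ connected. Then $\phi_u(D')\neq 0$, and $D'$ contains a path of length $n-1$ from $r$ to $u$ or to $u'$. Hence $n\geq 4$.

Lemma~\ref{lemdesc} now applies to $r$, so $\phi_r$ is thick. It is nonzero, and $d_{\phi_r}(s,u)\geq 4$ by Proposition~\ref{propdist}. This contradicts the minimality of $\phi$.
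\eop

\subsection{Proof of Lemma~\ref{lemdesc}}

Assume that $\psi_0=\phi_u$ is not thick. Define nonzero forms $\psi_1,\psi_2,\dots$ as follows.
\begin{itemize}
\item If $\psi_i\delta_p^q\neq 0$ for some $p,q$, let $\psi_{i+1}$ be such a form.
\item Otherwise, if $\psi_i\Omega_{pq}\neq 0$ for some $p,q$, let $\psi_{i+1}$ be such a form.
\end{itemize}
The degrees decrease, so the sequence stops at a nonzero thick form $\psi_m$ with $m\geq 1$.

We first prove by induction that {\em the distance from $s$ to every other leg is at least $3$ for every $\psi_i$, and no step involves $s$.\/} For $\psi_0$, the inequality follows from Lemma~\ref{lemthick}, from the hypothesis $d_\phi(s,u)\geq 4$ and from Proposition~\ref{propdist}. Assume that it holds for $\psi_i$. The two legs $p,q$ of the next step satisfy $d_{\psi_i}(p,q)\leq 2$, so $s\notin\{p,q\}$. After a fork, the distance from $s$ to $p$ is at least $3+3-2=4$ by (\ref{eqfork}). After a chord, the distances from $s$ to $p$ and to $q$ are at least $3+3-3=3$ by (\ref{eqchord}). The other distances from $s$ do not decrease.

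In particular, $\psi_m$ has at least two legs. There are three cases.

\medskip
\noindent{\em The form $\psi_m$ has exactly two legs.\/} Their distance is at least $3$, so $\psi_m$ vanishes on the strut. By (V2), $\psi_m(\lambda b)\neq 0$ for some $\lambda\in\Lambda$, where $b$ is the bubble. Write $\psi_m=\phi\circ O$, where $O$ is the composite of all the operations used, including $\mu_u^{u'}$. None of them involves $s$. Hence $O(b)$ is the image $E\in F(X)$ of the strut under $O$, with a bubble inserted in the edge of $s$. By (V1), $O(\lambda b)=\pm 2t\lambda E$. This is impossible because $\phi$ vanishes on $tF(X)$.

\medskip
\noindent{\em The form $\psi_m$ has at least three legs, and the last step is a fork.\/} We have just seen that $d_{\psi_m}(s,p)\geq 4$. So $\psi_m$ is a counterexample of lower degree than $\phi$.

\medskip
\noindent{\em The form $\psi_m$ has at least three legs, and the last step is a chord.\/} Then $\psi_m=\psi_{m-1}\Omega_{pq}$, and $\psi_{m-1}$ vanishes on all forks because forks were given priority. By Lemma~\ref{lemid}(c), $\psi_m$ is symmetric in $p,q$. By Lemmas~\ref{lemthick} and \ref{lemsym}, $d_{\psi_m}(p,q)\geq 4$. Again, $\psi_m$ is a counterexample of lower degree.

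\medskip
Each case is contradictory. This proves Lemma~\ref{lemdesc}, and therefore Theorem~\ref{thmmain}.
\eop

\subsection{Proof of Theorem~\ref{thmwidth}}

For $1\leq|X|\leq k+1$, let $W(X)\subset F(X)$ be spanned by the diagrams that can be built from the strut with at most $k+1$ legs at each stage. It is stable under permutations. We prove by induction on the degree that
$$F(X)=W(X)\ \ \mbox{if } |X|\leq k,\qquad F(X)=W(X)+F(X)^{\alt}\ \ \mbox{if } |X|=k+1.$$
This is clear in degree $0$, and when $|X|=1$.

In a given positive degree, all forks lie in $W(X)$ by induction. For $R\in F(X)^{\alt}$, the element $\Omega_{pq}R$ is a combination of forks by Lemma~\ref{lemid}(c). Thus the image of $\Omega_{pq}$ also lies in $W(X)$. Theorem~\ref{thmmain} gives $F(X)=W(X)+F(X)^{\alt}$ when $|X|\geq 3$.

Let $2\leq|X|\leq k$. By Lemma~\ref{lemremove}, any $R\in F(X)$ is the sum of a combination of forks and of some $\mu_u^{u'}R'$, where $R'$ has lower degree. If $|X|=2$, then $R'\in W(X\cup\{u'\})$ and we are done. If $|X|\geq 3$, we may assume that $R=\Alt(R)$. By induction, $R'$ is the sum of an element of $W(X\cup\{u'\})$ and of an alternating element. The latter does not contribute to $\Alt(R)$ by Lemma~\ref{lemid}(f). So $R\in W(X)$.

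When signs and labels are forgotten, each step offers at most $(k+1)+2\binom{k+1}{2}=(k+1)^2$ choices. Since each step raises the degree, at most $(k+1)^{2n}$ sequences end in degree $n$. This gives the bound.
\eop

\section{Diagrams with three or four legs}
\label{secfour}

\subsection{Three legs}

Let us prove that $F_3=\Lambda$ by induction on the degree. By (V1) and (V2), a fork of $F_3$ is either the unit of $\Lambda$, up to sign, or an element of $t\Lambda$. For $\lambda\in\Lambda$, we have $\Omega_{pq}\lambda=\pm t\lambda$ by (V1). So the three summands of Theorem~\ref{thmmain} lie in $\Lambda$. This proves the first assertion of Theorem~\ref{thmfew}, which implies that $B_3=0$.

\subsection{Two lemmas on symmetric pairs}

\begin{lemma}
\label{lemsign}
Let $\psi$ be a form that vanishes on forks and that is symmetric in $p,p'$. Let $q$ be a third leg. If $\psi(\Omega_{pq}+\Omega_{p'q})=0$, then $\psi\Omega_{pq}=\psi\Omega_{p'q}=0$.
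\end{lemma}
\bp The form $\chi=\psi\Omega_{pq}$ is symmetric in $p,q$ by Lemma~\ref{lemid}(c). On the other hand, $\chi\circ(pp')=\psi\Omega_{p'q}=-\chi$. No one-dimensional representation of $\mathfrak{S}_3$ takes different values on two transpositions. Hence $\chi=0$.
\eop

\begin{lemma}
\label{lempair}
Assume that $|X|\geq 3$. Let $\psi$ be a form on $F(X)$ that vanishes on forks and on $tF(X)$, and that is symmetric in $p,p'$. Assume that $\psi\Omega_{pp'}=0$, and that $\psi\Omega_{qr}=0$ for all $q\neq r$ outside $\{p,p'\}$. Then $\psi=0$.
\end{lemma}
\bp For $q\notin\{p,p'\}$, Lemma~\ref{lemid}(b) gives $\psi(\Omega_{pq}+\Omega_{p'q})=0$. By Lemma~\ref{lemsign}, $\psi$ is thick. It is therefore alternating by Theorem~\ref{thmmain}. Since it is also symmetric in $p,p'$, it vanishes.
\eop

\subsection{Four legs and the generators of $\Lambda$}

Let $M$ be the $\Lambda$--submodule of $F_4$ generated by the ladders with permuted labels.

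\begin{proposition}
\label{propfour}
$F_4=M+F_4^{\alt}$. The Klein group acts trivially on $F_4$.
\end{proposition}
\bp Since $F_3=\Lambda$, the forks of $F_4$ are $\Lambda$--multiples of trees. For any $p\neq q$, IHX shows that the four-legged trees are spanned by the two trees obtained by applying $\Omega_{pq}$ to two struts. Hence $\Omega_{pq}^n$ maps all forks to $M$, for every $n\geq 0$.

Assume that some nonzero form vanishes on $M+F_4^{\alt}$, and choose such a form $\phi$ of minimal degree. Since $M+F_4^{\alt}$ is stable under $t$, the form $\phi$ vanishes on $tF_4$. By Theorem~\ref{thmmain}, we may assume that $\phi\Omega_{12}\neq 0$. Let $n\geq 1$ be maximal such that $\psi=\phi\Omega_{12}^n\neq 0$.

The form $\psi$ vanishes on forks and on $tF_4$. It is symmetric in $1,2$ by Lemma~\ref{lemid}(c). Add the identities of Lemma~\ref{lemid}(b) for $q=1,2$ and subtract those for $q=3,4$. This gives $\psi\Omega_{34}=\psi\Omega_{12}=0$, which contradicts Lemma~\ref{lempair}.

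The ladder $L_n$ is invariant under $(12)(34)$ and under $(13)(24)$. The Klein group is normal in $\mathfrak{S}_4$ and consists of even permutations. So it acts trivially on both summands.
\eop

\noindent{\sc Proof of the second assertion of Theorem~\ref{thmfew}:}
By Lemma~\ref{lemremove}, $\Lambda$ is spanned by its unit, by $t\Lambda$ and by the images of $F_4$ under the maps $\mu$, up to relabelling. The image of $F_4^{\alt}$ is alternating because $F_3=\Lambda$. It is therefore zero by Lemma~\ref{lemid}(f).

By Proposition~\ref{propfour} and by induction on the degree, it suffices to express the $\mu_p^qL_n$ in terms of $t$ and $x_n$. The Klein symmetry leaves three cases. For $\{p,q\}=\{1,2\}$, we get $\pm t^n$. For $\{p,q\}=\{1,3\}$, we get $\pm x_n$. Finally, $L_n-(12)L_n$ is $\pm t^{n-1}$ times a tree, by IHX, and $\mu$ maps a four-legged tree to a rational multiple of $t$. So for $\{p,q\}=\{2,3\}$, we get the sum of $\pm x_n$ and of a rational multiple of $t^n$.
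\eop

\section{Diagrams with five legs}
\label{secfive}

It remains to prove that $F_4^{\alt}=0$ and that $B_5=0$. Both proofs rely on the same study of forms on $F_5$.

For $D\in F_4$, we write $D(v_1,v_2,v_3,v_4)$ for $D$ with the label $v_i$ in its $i$--th slot. A bracket $[p,q]$ in a slot means that this slot has the label $q$ and that the leg $p$ is grafted there. By AS, $[p,q]=-[q,p]$. In particular, a form that is symmetric in $p,q$ vanishes on the forks at $\{p,q\}$.

\subsection{Forms with two symmetric pairs}

\begin{proposition}
\label{proptwo}
Let $\chi$ be a form on $F_5$ that vanishes on forks and on $tF_5$. Assume that $F_4^{\alt}$ is zero in all degrees lower than the degree of $\chi$. Let $m,n\geq 0$. If $\psi=\chi\Omega_{12}^m\Omega_{34}^n$ is symmetric in $1,2$ and in $3,4$, then $\psi=0$.
\end{proposition}
\bp Assume that $\psi\neq 0$. Increasing $m$ and $n$ preserves the symmetries, so we may assume that $\psi\Omega_{12}=\psi\Omega_{34}=0$.

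Let us first prove that $\psi$ vanishes on forks. This is clear for the forks at $\{1,2\}$ and at $\{3,4\}$. By Lemma~\ref{lemid}(d), $\delta_1^5+\delta_2^5$ commutes with $\Omega_{12}^m\Omega_{34}^n$. Hence $\psi(\delta_1^5+\delta_2^5)=0$. The Klein symmetry gives
$$D(1,[5,2],3,4)=D([5,2],1,4,3),$$
so the symmetries of $\psi$ imply that $\psi\delta_2^5=\psi\delta_1^5$. Thus both are zero. By (\ref{eqleib}), $\psi(\delta_3^5+\delta_4^5)=0$, and the same argument gives $\psi\delta_3^5=\psi\delta_4^5=0$.

Up to the symmetries of $\psi$, the remaining forks are described by the form
$$\ell(D)=\psi\big(D([1,3],2,4,5)\big)$$
on $F_4$. Apply (\ref{eqleib}) to the graftings of $1$ on $D(3,2,4,5)$, and to the graftings of $3$ on $D(1,2,4,5)$. After discarding the forks already treated and using the symmetries of $\psi$, we get
$$\ell(D)=-\psi\big(D(4,2,[1,3],5)\big)=-\psi\big(D(2,[1,3],4,5)\big).$$
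So $\ell$ changes sign under the transpositions $(13)$ and $(12)$ of the slots. It is also invariant under the Klein group. It is therefore alternating, and it vanishes by the assumption on $F_4^{\alt}$.

Now add the identities of Lemma~\ref{lemid}(b) for $q=3,4,5$ and subtract those for $q=1,2$. This gives
$$\psi(\Omega_{35}+\Omega_{45})=\psi(\Omega_{12}-\Omega_{34})=0.$$
By Lemma~\ref{lemsign}, $\psi\Omega_{35}=\psi\Omega_{45}=0$. Lemma~\ref{lempair}, applied to the pair $1,2$, gives $\psi=0$.
\eop

\subsection{Forms with one symmetric pair}

\begin{lemma}
\label{lemone}
Let $\psi$ be a form on $F_5$ that is symmetric in $1,2$. Assume that it vanishes on the forks at the pairs contained in $\{3,4,5\}$, and on all elements that are alternating in $3,4,5$. Assume that $F_4^{\alt}$ is zero in all degrees lower than the degree of $\psi$. Then $\psi$ vanishes on all forks.
\end{lemma}
\bp For an ordering $(c,d,e)$ of $\{3,4,5\}$, set
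$$\ell_{cde}(D)=\psi\big(D([1,c],2,d,e)\big).$$
We must prove that these forms vanish. Equation (\ref{eqleib}) for the graftings of $c$ on $D(1,2,d,e)$ shows that $\ell_{cde}$ changes sign when the first two slots are exchanged. By the Klein symmetry, it also changes sign when the last two slots are exchanged. In particular, $\ell_{ced}=-\ell_{cde}$.

It therefore suffices to consider an element $D$, of degree one less than that of $\psi$, that is antisymmetric in its last two slots. Its cyclic sum over the last three slots is alternating in these slots, and hence in all four by the Klein symmetry. So this sum vanishes:
\begin{equation}
\label{eqbianchi}
D(v_1,v_2,v_3,v_4)+D(v_1,v_3,v_4,v_2)+D(v_1,v_4,v_2,v_3)=0.
\end{equation}
Call the second and third terms $D'$ and $D''$. Exchanging $v_3$ and $v_4$ maps $D'$ to $-D''$. By (\ref{eqbianchi}), the parts of $D'$ and of $D''$ that are antisymmetric in the last two slots are thus both equal to $-\frac12D$.

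Apply (\ref{eqleib}) to the graftings of $1$ on $D(c,2,d,e)$, and use the Klein symmetry to move the brackets to the first slot. We get
$$\psi\big(D([1,c],2,d,e)+D([1,d],e,c,2)+D([1,e],d,2,c)\big)=0.$$
This reads $\ell_{cde}(D)+\ell_{dec}(D')+\ell_{ecd}(D'')=0$, that is, $2\ell_{cde}(D)=\ell_{dec}(D)+\ell_{ecd}(D)$. Hence $\ell_{cde}(D)$ is the average of its three cyclic permutations. Since $\ell_{ced}=-\ell_{cde}$, it is the value of $\psi$ on the antisymmetrization of $D([1,c],2,d,e)$ in $3,4,5$. This value is zero by assumption.
\eop

\subsection{End of the proof of Theorem~\ref{thmfew}}

\noindent{\sc Proof that $F_4^{\alt}=0$:}
Otherwise, let $\phi$ be a nonzero alternating form of minimal degree on $F(\{u,p,q,r\})$. By minimality, it vanishes on the multiples of $t$. It vanishes on forks, since they are $\Lambda$--multiples of trees, and since the antisymmetrization of a four-legged tree is zero by IHX. By Lemma~\ref{lemid}(c), $\phi$ is thick.

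Set $\chi=\phi\mu_u^{u'}$. This is a nonzero form with five legs, by Lemma~\ref{lemremove}. It is alternating in $u,u'$ and in $p,q,r$, and it vanishes on the multiples of $t$. It also vanishes on forks. Indeed, $\mu_u^{u'}$ maps a fork at $\{u,u'\}$ to a diagram that contains a bubble, and it maps any other fork to a diagram with a path of length at most $2$ between two legs. Moreover, $\chi\Omega_{uu'}=0$ by Lemma~\ref{lemid}(e), and $\chi$ vanishes on the chords between $p$, $q$ and $r$.

Set
$$\psi_{m,n}=\chi\,\Omega_{u'p}^m\,\Omega_{uq}^n.$$
By Lemma~\ref{lemid}(c), this form is symmetric in $u',p$ if $m\geq 1$, and it is symmetric in $u,q$ if $n\geq 1$. Proposition~\ref{proptwo} shows that $\psi_{m,n}=0$ when $m\geq 1$ and $n\geq 1$.

Assume that $\psi_{1,0}\neq 0$, and let $m\geq 1$ be maximal such that $\psi=\psi_{m,0}\neq 0$. We check the hypotheses of Lemma~\ref{lemone} for the pair $u',p$ and the triple $u,q,r$. The operations $\delta$ within this triple commute with $\Omega_{u'p}$, so $\psi$ vanishes on the corresponding forks. Let $E_0$ be alternating in $u,q,r$, and set $E=\Omega_{u'p}^mE_0$. By Lemma~\ref{lemid}(a),
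$$\mu_u^{u'}E+\mu_q^{u'}E+\mu_r^{u'}E+\mu_p^{u'}E=0.$$
The first three terms have the same image $\psi(E_0)$ under $\phi$, because $E$ and $\phi$ are both alternating in $u,q,r$. The last term is a multiple of $t$ by Lemma~\ref{lemid}(e). Hence $\psi(E_0)=0$.

By Lemma~\ref{lemone}, $\psi$ vanishes on all forks. We have $\psi\Omega_{u'p}=0$ by maximality, and $\psi\Omega_{uq}=\psi_{m,1}=0$. Exchanging $q$ and $r$ gives $\psi\Omega_{ur}=0$. Finally, $\psi\Omega_{qr}=0$ because $\chi\Omega_{qr}=0$. This contradicts Lemma~\ref{lempair}.

Thus $\chi\Omega_{u'p}=0$, and the antisymmetries of $\chi$ show that $\chi$ is thick. By Theorem~\ref{thmmain}, $\chi$ is alternating. Then $\chi=\phi\circ\Alt\circ\mu_u^{u'}\circ\Alt$, which is zero by Lemma~\ref{lemid}(f). This contradiction, together with Proposition~\ref{propfour}, proves the third assertion of Theorem~\ref{thmfew}.
\eop

\noindent{\sc Proof that $B_5=0$:}
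Otherwise, let $\chi$ be a nonzero form of minimal degree on $F_5$ that is invariant under all permutations. It vanishes on forks by AS, and on $tF_5$ by minimality. Since $F_4^{\alt}=0$, Proposition~\ref{proptwo} with $m=n=0$ gives $\chi=0$.
\eop

\begin{thebibliography}{Les2}

\bibitem[BN]{BN} D. Bar-Natan, {\em On the Vassiliev knot invariants}, Topology 34 (1995), 423--472.

\bibitem[GK]{GK} S. Garoufalidis, A. Kricker, {\em A rational noncommutative invariant of boundary links}, Geom. Topol. 8 (2004), 115--204.

\bibitem[GR]{GR} S. Garoufalidis, L. Rozansky, {\em The loop expansion of the Kontsevich integral, the null-move and $S$--equivalence}, Topology 43 (2004), 1183--1210.

\bibitem[KS]{KS} D. Khudoteplov, A. Sleptsov, {\em Diagrammatic technique for Vogel's universality}, arXiv:2605.12911.

\bibitem[Kn0]{Kn0} J. Kneissler, {\em The number of primitive Vassiliev invariants up to degree twelve}, arXiv:q-alg/9706022.

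\bibitem[Kn1]{Kn1} J. Kneissler, {\em On spaces of connected graphs I: Properties of ladders}, arXiv:math/0301018.

\bibitem[Kn2]{Kn2} J. Kneissler, {\em On spaces of connected graphs II: Relations in the algebra $\Lambda$}, arXiv:math/0301019.

\bibitem[Ko]{Ko} A. I. Kostrikin, {\em Around Burnside}, Springer, 1990.

\bibitem[Ku]{Ku} G. Kuperberg, {\em Odd Vassiliev invariants vanish at four loops}, arXiv:2608.11334.

\bibitem[Le]{Le} T. T. Q. Le, {\em An invariant of integral homology $3$--spheres which is universal for all finite type invariants}, in Solitons, geometry, and topology: on the crossroad, Amer. Math. Soc., 1997, 75--100.

\bibitem[Les1]{Les1} C. Lescop, {\em On the cube of the equivariant linking pairing for knots and $3$--manifolds of rank one}, arXiv:1008.5026.

\bibitem[Les2]{Les2} C. Lescop, {\em A universal equivariant finite type knot invariant defined from configuration space integrals}, arXiv:1306.1705.

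\bibitem[MO]{MO} D. Moskovich, T. Ohtsuki, {\em Vanishing of $3$--loop Jacobi diagrams of odd degree}, J. Combin. Theory Ser. A 114 (2007), 919--930.

\bibitem[PM]{PM} B. Patureau-Mirand, {\em Caract\`eres sur l'alg\`ebre de diagrammes trivalents $\Lambda$}, Geom. Topol. 6 (2002), 563--607.

\bibitem[Vo]{Vo} P. Vogel, {\em Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011), 1292--1339.

\bibitem[Za]{Za} D. Zagier, {\em Vassiliev invariants and a strange identity related to the Dedekind eta-function}, Topology 40 (2001), 945--960.

\end{thebibliography}
\end{document}
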